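\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{keylemma}[theorem]{Key lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Flattening hyperbolic polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every piecewise hyperbolic $\CAT(-1)$ complex carries a piecewise Euclidean $\CAT(0)$ metric with the same symmetries.
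The converse fails: there is a word-hyperbolic group that acts geometrically on a piecewise Euclidean $\CAT(0)$ complex, but on no piecewise hyperbolic $\CAT(-1)$ complex.
\end{abstract}

\section{Introduction}

\parbf{Main result.}
Suppose that a space is glued from convex polytopes along isometries of their faces.
We call it a \emph{hyperbolic complex} if the polytopes have constant curvature $-1$, and a \emph{Euclidean complex} if they are flat.
All complexes are assumed to be connected and to have finitely many isometry types of cells.

A $\CAT(-1)$ space is $\CAT(0)$, so one expects that a $\CAT(-1)$ hyperbolic complex can be turned into a $\CAT(0)$ Euclidean complex.
The obvious attempt is to take a fine triangulation and replace each simplex by the flat one with the same edges.
But this changes the dihedral angles, while the curvature bound depends on the absence of closed geodesics shorter than $2\pi$ in the links.
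The latter condition is not open, even at the points where the space is smooth.
Nevertheless, the expectation is correct.

\begin{maintheorem}\label{thm:main}
Let $K$ be a locally $\CAT(-1)$ hyperbolic complex and $\eps>0$.
Then there is a locally $\CAT(0)$ Euclidean complex $K'$ and a $(1+\eps)$-bi-Lipschitz homeomorphism $K\to K'$ that conjugates every cellular isometry of $K$ to a cellular isometry of $K'$.
\end{maintheorem}

Note that $K$ may branch, may have any dimension, and does not have to be locally finite.

An action on a complex will be called \emph{geometric} if it is proper, cocompact, and by cellular isometries.
A group is called \emph{PH $\CAT(-1)$} if it acts geometrically on a $\CAT(-1)$ hyperbolic complex, and \emph{PE $\CAT(0)$} if it acts geometrically on a $\CAT(0)$ Euclidean complex.
By the main theorem and the Cartan--Hadamard theorem, \textit{every PH $\CAT(-1)$ group is PE $\CAT(0)$.}

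The curvature conjecture in the survey of Jon McCammond \cite{mccammond} predicts that several classes of negatively curved groups coincide.
Among them are the PH $\CAT(-1)$ groups and the word-hyperbolic PE $\CAT(0)$ groups.
We have just stated one inclusion between these two classes.
The other one turns out to be false.

\begin{theorem}\label{thm:converse}
There is a word-hyperbolic PE $\CAT(0)$ group that is not PH $\CAT(-1)$.
\end{theorem}

Ruth Charney, Michael Davis, and G\'abor Moussong \cite{CDM} constructed nonpositively curved piecewise Euclidean metrics on hyperbolic \emph{manifolds}.
We use their idea of replacing the hyperboloid by a convex polyhedral hypersurface in Minkowski space.
Our contribution is a choice of such hypersurfaces, one for each cell, that fit together and leave the normal cone of every face unchanged.
Some restriction on the cells is necessary: Michael Davis, Boris Okun, and Fangyang Zheng \cite{DOZ} found nonpositively curved locally symmetric manifolds that admit no nonpositively curved piecewise Euclidean metric.

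In the direction of Theorem~\ref{thm:converse}, Noel Brady and John Crisp \cite{BC} gave a word-hyperbolic group with a two-dimensional $\CAT(0)$ model whose $\CAT(-1)$ models have dimension at least three.
In our example no dimension is sufficient for a hyperbolic complex.
A recent preprint \cite{openai} constructs a word-hyperbolic group with no geometric $\CAT(0)$ action; that group lies in neither of our two classes.

Our example is a lattice acting on the complex hyperbolic plane.
In particular, it does act geometrically on a $\CAT(-1)$ space, and we do not decide whether every word-hyperbolic $\CAT(0)$ group does.
Its Euclidean model was constructed by Dmitri Panov \cite{panov}, in connection with questions of Gromov and of Davis and Moussong.
What we prove is the following.

\begin{proposition}\label{prop:kahler}
Let $M$ be a closed aspherical K\"ahler manifold of complex dimension at least $2$.
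Then $\pi_1M$ is not PH $\CAT(-1)$.
\end{proposition}

For actions on real hyperbolic space this is due to Joseph Sampson \cite{sampson}; see also the work of James Carlson and Domingo Toledo \cite{CT}.
Their argument rests on a version of the Bochner formula of Yum-Tong Siu.
It was carried over to Euclidean buildings by Mikhael Gromov and Richard Schoen \cite{GS}, and to hyperbolic buildings by Georgios Daskalopoulos, Chikako Mese, and Alina Vdovina \cite{DMV}.
These proofs use apartments to show that a harmonic map has a small singular set.
A general complex has no apartments.
Instead of estimating the singular set, we determine the sign of its contribution to the formula.

\parbf{Structure of the paper.}
Section~\ref{sec:defs} fixes the notation.
In Section~\ref{sec:cones} we recall why convex spacelike polyhedral cones are $\CAT(0)$.

In Section~\ref{sec:key} we prove the key lemma.
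It provides a weighted net such that the nearest net points to any point of a face belong to that face.
The main theorem is deduced in Section~\ref{sec:proof}.

The last two sections do not use the main theorem.
In Section~\ref{sec:harmonic} we study the linearized curvature of the metric induced by a harmonic map.
In Section~\ref{sec:converse} we prove Proposition~\ref{prop:kahler} and Theorem~\ref{thm:converse}.

\section{Definitions}\label{sec:defs}

\parbf{Complexes.}
Our reference is \cite[I.7 and II.5]{BH}.
A complex is equipped with its length metric, and the distance between $x$ and $y$ is denoted by $|x-y|$.
The second barycentric subdivision of a complex is simplicial and invariant under cellular isometries.
So we may assume that our hyperbolic complexes are simplicial.

The \emph{tangent cone} at a point is glued from the tangent cones of the cells that contain the point.
We use the link condition in the following form \cite[I.7.39, II.3.14, II.5.2]:
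\textit{a hyperbolic (Euclidean) complex is locally $\CAT(-1)$ (respectively, locally $\CAT(0)$) if and only if all its tangent cones are $\CAT(0)$.}

\parbf{Minkowski space.}
Let $\sigma$ be a hyperbolic $k$-simplex.
Realize it in the hyperboloid $\HH^k\subset\RR^{k,1}$, and denote this copy of $\RR^{k,1}$ by $V_\sigma$.
The rays from the origin through $\sigma$ form a simplicial cone $\Cone\sigma\subset V_\sigma$.
We write $x*y$ for minus the Minkowski product, so that
\[x*y=\cosh|x-y|\quad\text{for}\quad x,y\in\sigma.\]
Distances between points of a given simplex are always measured in that simplex.

\parbf{Normal cones.}
Let $\rho$ be a face of $\sigma$; the case $\rho=\sigma$ is allowed.
Then $V_\sigma=V_\rho\oplus V_\rho^\perp$, and the second summand is Euclidean.
Denote by $C_{\rho,\sigma}$ the projection of $\Cone\sigma$ to $V_\rho^\perp$.
Near a relative interior point of $\Cone\rho$, the set $\Cone\sigma$ coincides with $V_\rho\times C_{\rho,\sigma}$.

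For a simplex $\rho$ in a hyperbolic complex $K$, the cones $C_{\rho,\sigma}$ for $\sigma\supset\rho$ glue into the \emph{normal cone} $C_\rho$.
The tangent cone of $K$ at an interior point of $\rho$ is $\RR^{\dim\rho}\times C_\rho$.
In particular, \textit{if $K$ is locally $\CAT(-1)$, then every $C_\rho$ is $\CAT(0)$.}

\section{Spacelike cones}\label{sec:cones}

The following lemma restates the fact that the polar dual of a hyperbolic polytope is $\CAT(1)$.
This is a theorem of Charney and Davis \cite{CD}, proved in dimension three by Igor Rivin and Craig Hodgson \cite{RH}.
We include a short proof.

\begin{lemma}\label{lem:cone}
Let $Q$ be a finite nonempty set of future timelike vectors in $\RR^{k,1}$.
Then the polyhedral cone
\[Z=\{\,a\in\RR^{k,1}:\min_{q\in Q}a*q=0\,\}\]
is spacelike, and its induced length metric is $\CAT(0)$.
\end{lemma}

\begin{proof}
Write $q=(\bar q,q_0)\in\RR^k\times\RR$.
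Then $Z$ is the graph of the convex function
\[f(x)=\max_{q\in Q}\ \langle x,\bar q\rangle/q_0,\]
whose Lipschitz constant is less than $1$.
We identify $Z$ with $\RR^k$.
Its metric $d$ is defined by the length
\[\length\alpha=\int\sqrt{|\alpha'|^2-|(f\circ\alpha)'|^2}.\]

Let $\chi_t$ be a smooth probability density supported in the $t$-ball around the origin.
Denote by $f_t$ the convolution of $f$ with $\chi_t$, and by $\length_t$ and $d_t$ the corresponding length and metric.
The graph of $f_t$ is a smooth, complete, convex, spacelike hypersurface.
By the Gauss equation in Minkowski space, its sectional curvature is nonpositive.
Thus $d_t$ is $\CAT(0)$.
The four-point $\CAT(0)$ condition survives pointwise limits, so it is sufficient to show that $d_t\to d$ as $t\to0$.

Let $\alpha$ be a smooth curve from $x$ to $y$.
Since $s\mapsto\sqrt{c^2-s^2}$ is concave, Jensen's inequality gives
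\[\length_t\alpha\ge\int\length(\alpha-z)\cdot\chi_t(z)\,dz\ge d(x,y)-2t.\]
Hence $\liminf d_t\ge d$.

If $\alpha$ is a line segment, then the convex functions $f_t\circ\alpha$ converge to $f\circ\alpha$, so their derivatives converge almost everywhere.
It follows that $\length_t\alpha\to\length\alpha$ for every broken line $\alpha$.
Hence $\limsup d_t\le d$.
\end{proof}

\section{Key lemma}\label{sec:key}

We are going to choose a net in every simplex and give an advantage to the points chosen in simplices of lower dimension.
Weights are used in a similar way to protect faces in Delaunay meshing \cite{CDR}.

\begin{keylemma}\label{lem:key}
Let $K$ be a simplicial hyperbolic complex and let $\delta>0$ be sufficiently small.
Then one can assign to each simplex $\tau$ a finite nonempty set $N_\tau\subset\tau$ and a weight $w_\tau\in[e^{-\delta},1]$, compatibly with all isometries between simplices, so that the following holds.

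Let $x$ be a point in a simplex $\sigma$.
Suppose that $(\tau,p)$ minimizes
\[w_\tau\cdot\cosh|x-p|\]
among all pairs such that $\tau$ is a face of $\sigma$ and $p\in N_\tau$.
Then
\begin{enumerate}
\item[(a)] every face of $\sigma$ that contains $x$ also contains $\tau$;
\item[(b)] $\cosh|x-p|\le e^\delta$.
\end{enumerate}
\end{keylemma}

\begin{proof}
For a face $\tau$ of $\sigma$, consider the function
\[f_\tau(x)=\log\cosh\dist(x,\tau)\]
on $\sigma$.
Up to a bounded factor, $f_\tau(x)$ is the square of the sum of the barycentric coordinates of $x$ at the vertices outside $\tau$.
If $x$ lies in a face $\rho$, then this sum is the same for $\tau$ and for $\tau\cap\rho$, and it equals $1$ if $\tau\cap\rho=\emptyset$.
Since $K$ has finitely many shapes, there is a constant $\Lambda\ge1$, depending only on $K$, such that for $x\in\rho$ we have
\begin{equation}\label{eq:Lambda}
\begin{aligned}
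f_{\tau\cap\rho}(x)&\le\Lambda\cdot f_\tau(x)&&\text{if}\quad\tau\cap\rho\ne\emptyset,\\
f_\tau(x)&\ge1/\Lambda&&\text{if}\quad\tau\cap\rho=\emptyset.
\end{aligned}
\end{equation}

Assume that $\delta\le1/\Lambda$.
Set $n=\dim K$ and
\[a_k=\delta\cdot(3\Lambda)^{-k},\qquad
w_\tau=\exp(-a_{\dim\tau}),\qquad
F_\tau=f_\tau-a_{\dim\tau}.\]
For each isometry type of simplices, choose a finite $\tfrac{a_n}2$-net that is invariant under the isometry group of the simplex.
This defines the sets $N_\tau$.
Since $\log\cosh$ is $1$-Lipschitz,
\begin{equation}\label{eq:net}
F_\tau(x)\le\min_{p\in N_\tau}\log\bigl(w_\tau\cdot\cosh|x-p|\bigr)<F_\tau(x)+a_n.
\end{equation}

\medskip\noindent(a)
Suppose that $x\in\rho$ and $\tau\not\subset\rho$.
By \eqref{eq:net}, it is sufficient to find a face $\tau'$ such that
\[F_{\tau'}(x)\le F_\tau(x)-a_n.\]
Set $k=\dim\tau$.
If $f_\tau(x)\ge a_k$, then $F_\tau(x)\ge0$ and $F_\rho(x)\le-a_n$, so we can take $\tau'=\rho$.

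Otherwise $f_\tau(x)<a_k\le1/\Lambda$.
By \eqref{eq:Lambda}, the face $\tau'=\tau\cap\rho$ is nonempty.
Its dimension is less than $k$, and therefore
\[F_{\tau'}(x)\le\Lambda\cdot a_k-a_{k-1}=-2\Lambda\cdot a_k\le-2a_k\le F_\tau(x)-a_n.\]

\medskip\noindent(b)
Since $F_\sigma\le-a_n$, inequality \eqref{eq:net} for $\sigma$ shows that the minimal value is less than $1$.
Therefore $\cosh|x-p|\le1/w_\tau\le e^\delta$.
\end{proof}

\section{Assembling the proof}\label{sec:proof}

\begin{proof}[Proof of the main theorem]
Apply the key lemma with a small $\delta$.
For each simplex $\sigma$, consider the finite set of future timelike vectors
\[P_\sigma=\{\,w_\tau\cdot p:\tau\subset\sigma,\ p\in N_\tau\,\}\subset V_\sigma\]
and the function
\[\Phi_\sigma(y)=\min_{q\in P_\sigma}y*q.\]
This function is concave, positively homogeneous, and positive on $\sigma$.
By \ref{lem:key}(a),
\begin{equation}\label{eq:restrict}
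\Phi_\sigma=\Phi_\rho\quad\text{on}\quad\Cone\rho
\end{equation}
for every face $\rho$ of $\sigma$.

\medskip\noindent\textit{The complex.}
Set
\[\sigma'=\{\,y\in\Cone\sigma:\Phi_\sigma(y)=1\,\}.\]
This is a union of compact faces of the convex polyhedron
\[\Pi_\sigma=\{\,y\in\Cone\sigma:\Phi_\sigma(y)\ge1\,\}.\]
Each of these faces lies in a spacelike hyperplane $y*q=1$, so it is a Euclidean polytope.
By \eqref{eq:restrict}, $\Pi_\rho$ is a face of $\Pi_\sigma$, and $\rho'=\sigma'\cap V_\rho$ is a subcomplex of $\sigma'$.
Gluing the complexes $\sigma'$ along these inclusions, we obtain a Euclidean complex $K'$ with finitely many shapes.

The radial projections $x\mapsto x/\Phi_\sigma(x)$ combine into a bijection $K\to K'$.
The nets and weights are compatible with isometries between simplices.
Hence every cellular isometry of $K$ induces a cellular isometry of $K'$.

\medskip\noindent\textit{The distortion.}
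Consider the convex polytope in $\sigma$ on which a given pair $(\tau,p)$ is minimizing.
There our map is the projection to the Klein model centered at $p$, followed by the dilation with factor $1/w_\tau$.
At distance $r$ from $p$, it multiplies the lengths of radial and tangential vectors by
\[\frac1{w_\tau\cdot\cosh^2r}\quad\text{and}\quad\frac1{w_\tau\cdot\cosh r}\]
respectively.
By \ref{lem:key}(b), both factors lie in $[e^{-2\delta},e^{2\delta}]$.
The map and its inverse send broken geodesics to broken geodesics.
Therefore it is an $e^{2\delta}$-bi-Lipschitz homeomorphism, and we can assume that $e^{2\delta}\le1+\eps$.

\medskip\noindent\textit{The curvature.}
Fix $y\in K'$.
Let $x\in K$ be the corresponding point, and let $\rho$ be the simplex that contains $x$ in its interior.
Set
\[Q=\{\,q\in P_\rho:y*q=1\,\},\qquad
Z=\{\,a\in V_\rho:\min_{q\in Q}a*q=0\,\}.\]

Choose any simplex $\sigma\supset\rho$.
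By \ref{lem:key}(a), we have $y*q>1$ for all $q\in P_\sigma\setminus Q$.
Since $Q\subset V_\rho$, it follows that
\[\Phi_\sigma(y+a+b)=1+\min_{q\in Q}a*q\]
for all small $a\in V_\rho$ and $b\in V_\rho^\perp$.
The right-hand side does not depend on $b$.
Consequently, near $y$ the set $\sigma'$ coincides with the orthogonal product
\[(y+Z)\times C_{\rho,\sigma}.\]

These identifications agree on common faces, and $Z$ does not depend on $\sigma$.
Thus the tangent cone of $K'$ at $y$ is isometric to $Z\times C_\rho$.
The first factor is $\CAT(0)$ by Lemma~\ref{lem:cone}.
The second is $\CAT(0)$ since $K$ is locally $\CAT(-1)$.
By the link condition, $K'$ is locally $\CAT(0)$.
\end{proof}

\section{Linearized curvature}\label{sec:harmonic}

In this section $(M,g)$ is a closed Riemannian manifold of real dimension $m\ge2$, and $X$ is a compact locally $\CAT(0)$ length space.

\parbf{Harmonic maps.}
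Every homotopy class of maps $M\to X$ contains a Lipschitz energy minimizer $u$; see \cite[Section 2.7]{KS}.
We need the following standard properties of $u$; see \cite[Section 2]{GS} and \cite[Section 2]{KS}, as well as \cite{kirchheim} for (i) and \cite{fuglede} for (iv).
In (ii) and (iv) the map is lifted to the universal covers.
\begin{enumerate}
\item[(i)] There is a bounded measurable nonnegative symmetric tensor $h$ on $M$ such that
\[|u(x)-u(\exp_xa)|^2=h(a,a)+o(|a|^2)\]
for almost all $x$.
Its trace $e$ is the energy density.
\item[(ii)] $\Delta|u-p|^2\ge2e$ for every point $p$.
\item[(iii)] $\Div h=\tfrac12\,de$; this expresses stationarity under variations of the domain.
\item[(iv)] The distance from $u$ to a closed convex set is subharmonic, and so is the squared distance from $u$ to another energy minimizer.
\end{enumerate}
Derivatives are understood in the sense of distributions.
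The letter $C$ will denote constants that do not depend on the small parameters $r$, $s$, and $t$.

\parbf{The tensor $R$.}
We write $\Rm(g)$ for the $(0,4)$ curvature tensor, with the sign for which $\Rm(a,b,b,a)$ is the sectional curvature of an orthonormal pair.
For smooth $h$, set
\[R[h]=\tfrac{d}{d\lambda}\Rm(g+\lambda h)\big|_{\lambda=0}.\]
This is a linear differential operator with smooth coefficients.
So, for the tensor $h$ in (i), we get a distribution $R=R[h]$ with values in algebraic curvature tensors.

\begin{proposition}\label{prop:singular}
The distribution $R$ is a measure.
Write its singular part as $R_0\cdot\mu$, where $\mu$ is a positive measure and $|R_0|=1$.
Then at $\mu$-almost every point there are real $2$-forms $\omega_j$ such that
\[R_0(a,b,c,d)=-\sum_j\omega_j(a,b)\cdot\omega_j(d,c).\]
\end{proposition}

The proof takes the rest of the section.
For nearby points $x,y\in M$, let $\gamma\colon[0,1]\to M$ be the geodesic from $x$ to $y$.
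Set
\[U(x,y)=|u(x)-u(y)|^2,\qquad
E(x,y)=\int_0^1h(\gamma',\gamma'),\qquad
D=E-U.\]
By (i) and the Cauchy--Schwarz inequality, $D\ge0$ almost everywhere.

Fix a smooth radial probability density $\psi$ on $\RR^m$ that is positive exactly in the open unit ball.
Let $G\ge0$ be the radial function that vanishes outside this ball and satisfies $\Delta G=\psi-\delta_0$.
Integrating this equation against $|b|^2$, we get
\[c_0:=\tfrac1m\int|b|^2\psi(b)\,db=2\int G(b)\,db.\]
We regard $\psi$ and $G$ as functions on each tangent space.

For $f=|u-p|^2$ and small $s>0$ we have the mean value inequality
\begin{equation}\label{eq:mean}
\begin{aligned}
\int f(\exp_xsb)\,\psi(b)\,db\ \ge\ f(x)&+2s^2\int e(\exp_xsb)\,G(b)\,db\\
&-Cs^2\Bigl(s^2+\sup_{B(x,s)}f\Bigr).
\end{aligned}
\end{equation}
Indeed, test (ii) with the function $G_s(z)=s^{2-m}G(z/s)$ written in normal coordinates at $x$.
Its Riemannian and Euclidean Laplacians differ by $O(|z|\cdot|\nabla G_s|)$, which has integral $O(s^2)$.
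The volume density on its support is $1+O(s^2)$.
These two errors give the last term.

\begin{lemma}\label{lem:defect}
For small $s>0$,
\[\iint_{|x-y|\le s}D(x,y)\,dx\,dy\le Cs^{m+4}.\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:mean} with $p=u(x)$, so that $f(x)=0$ and $f\le Cs^2$ on $B(x,s)$.
Then integrate over $x$.
Since the geodesic flow preserves $|b|$ and the measure $dx\,db$, we obtain
\begin{align*}
\iint U(x,\exp_xsb)\,\psi(b)\,db\,dx&\ge c_0s^2\int_Me-Cs^4,\\
\iint E(x,\exp_xsb)\,\psi(b)\,db\,dx&=c_0s^2\int_Me.
\end{align*}
Subtract the first line from the second.
Since $D\ge0$ and $\psi$ is bounded away from zero for $|b|\le\tfrac12$, the estimate follows for $s/2$.
\end{proof}

We will use the following observation twice.
Suppose that a bounded function is composed with a smooth family of diffeomorphisms and integrated against a test function.
By a change of variables, the dependence on the parameter can be moved to the test function.
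Therefore a Taylor expansion in the parameter that is valid for smooth functions remains valid, in the sense of distributions, for bounded ones.

\begin{lemma}\label{lem:measure}
The distribution $R$ is a measure.
\end{lemma}

\begin{proof}
Identify the tangent spaces with $\RR^m$ using a local orthonormal frame.
Given $x$, $a$, and $b$, consider the points
\[x_1=\exp_x(ta),\quad x_2=\exp_x(tb),\quad x_3=\exp_x(-ta),\quad x_4=\exp_x(-tb).\]
For a function $F$ of two points, set
\[\square F=\sum_{i\bmod4}F(x_i,x_{i+1})-F(x_1,x_3)-F(x_2,x_4).\]
The quadrilateral inequality in $\CAT(0)$ spaces says that $\square U\ge0$.
Hence
\begin{equation}\label{eq:box}
-\square E\le D(x_1,x_3)+D(x_2,x_4)
\end{equation}
for almost all $(x,a,b)$.

We claim that, as distributions in $(x,a,b)$,
\begin{equation}\label{eq:expansion}
\square E=-\tfrac43\,t^4\,R(a,b,b,a)+O(t^5).
\end{equation}
For fixed $a$ and $b$, a point that divides the geodesic $[x_ix_j]$ in a fixed ratio depends on $x$ by a diffeomorphism close to the identity.
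By the observation above, we may therefore assume that $h$ is smooth.
Then $E$ is the derivative at $\lambda=0$ of the squared distance of $g_\lambda=g+\lambda h$.
Let $p_i$ be the $g_\lambda$-normal coordinates of $x_i$ at $x$; they differ from $\pm ta$ or $\pm tb$ by $O(\lambda t^2)$.
The squared $g_\lambda$-distance from $x_i$ to $x_j$ is
\[|p_i-p_j|_{g_\lambda}^2-\tfrac13\Rm(g_\lambda)(p_i,p_j,p_j,p_i)+O(t^5),\]
and this expansion can be differentiated in $\lambda$.
The operation $\square$ turns the first term into $|p_1-p_2+p_3-p_4|_{g_\lambda}^2=O(\lambda^2)$.
The second term gives \eqref{eq:expansion}.

Let $\eta(x,a,b)\ge0$ be a test function supported in a fixed compact set.
The Jacobian of $(x,a)\mapsto(x_1,x_3)$ is comparable to $t^m$, and the same holds for the other diagonal.
By Lemma~\ref{lem:defect}, the integral of $\eta$ against the right-hand side of \eqref{eq:box} is at most $Ct^4\sup\eta$.
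Thus the distribution $T=R(a,b,b,a)$ satisfies
\[T(\eta)\le C\sup\eta.\]
Applying this to $(\sup\eta)\cdot\chi-\eta$, where $\chi$ is a fixed cutoff equal to $1$ on our compact set, we get a similar lower bound.
So $T$ is a measure.
Finally, an algebraic curvature tensor is determined by its values on quadruples $(a,b,b,a)$.
Hence each component of $R$ is obtained by integrating $T$ against a test function of $(a,b)$.
\end{proof}

The next lemma is a variant of the difference quotient argument in \cite[Section 2.4]{KS}.
We denote by $\Delta h$ the trace of $\nabla^2h$.

\begin{lemma}\label{lem:laplace}
The inequality $(\Delta h)(a,a)\ge-C$ holds in the sense of distributions on $\{\,(x,a)\in TM:|a|<1\,\}$.
\end{lemma}

\begin{proof}
Let $y=\exp_x(ta)$ and $0<s\le t$.
For $b\in T_xM$, denote by $b'\in T_yM$ its parallel translate along $[xy]$.
Set $x_s=\exp_x(sb)$ and $y_s=\exp_y(sb')$.
By the quadrilateral inequality,
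\[U(x,y_s)+U(x_s,y)\le U(x,y)+U(x_s,y_s)+U(x,x_s)+U(y,y_s).\]
Integrate against $\psi(b)$ and apply \eqref{eq:mean} to both terms on the left.
We get
\begin{equation}\label{eq:coupling}
s^{-2}\int\bigl[U(x_s,y_s)-U(x,y)\bigr]\psi(b)\,db\ge-Ct^2+\beta_s(x)+\beta_s(y),
\end{equation}
where
\[\beta_s(x)=2\int e(\exp_xsb)\,G(b)\,db-s^{-2}\int U(x,\exp_xsb)\,\psi(b)\,db.\]
As $s\to0$, both terms of $\beta_s$ converge to $c_0e$ boundedly and almost everywhere.
Hence $\beta_s\to0$ in $L^1$.

Define $U_t(x,a)=t^{-2}U(x,\exp_xta)$, and define $a_s$ by $y_s=\exp_{x_s}(ta_s)$.
The pair $(x_s,a_s)$ depends smoothly on all variables, also at $t=0$.
For $t=0$, the vector $a_s$ is the Jacobi field along $s\mapsto x_s$ with initial value $a$ and vanishing initial derivative.
Consider the differential operator on $TM$ given by
\[L_tF(x,a)=\sum_b\tfrac{d^2}{ds^2}F(x_s,a_s)\big|_{s=0},\]
where $b$ runs through an orthonormal basis.

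Letting $s\to0$ in \eqref{eq:coupling} and using the observation above, we obtain $L_tU_t\ge-C$.
Now let $t\to0$.
The coefficients of $L_t$ converge smoothly to those of $L_0$, and $U_t\to h(a,a)$ boundedly and almost everywhere.
Therefore $L_0[h(a,a)]\ge-C$.
By the Jacobi equation,
\[L_0[h(a,a)]=(\Delta h)(a,a)-2h(\Ric_g a,a),\]
and the last term is bounded.
\end{proof}

We also need the theorem of Guido De Philippis and Filip Rindler \cite[Theorem 1.1 and Remark 1.3]{DPR}:
\textit{Let $\nu$ be a vector-valued Radon measure on an open set in $\RR^m$, and let $A_i$ be constant matrices such that $\sum A_i\partial_i\nu$ is a measure.
Then, almost everywhere with respect to the singular part of $|\nu|$, the vector $d\nu/d|\nu|$ lies in the kernel of $\sum\xi_iA_i$ for some $\xi\ne0$.}

\begin{proof}[Proof of Proposition~\ref{prop:singular}]
The first statement is Lemma~\ref{lem:measure}.

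Denote by $\Ric R$ the Ricci contraction of $R$ with respect to $g$.
Up to terms of order zero in $h$, it equals the linearized Ricci tensor
\[\tfrac12\bigl(-\Delta h_{ij}+\nabla_i(\Div h)_j+\nabla_j(\Div h)_i-\nabla_i\nabla_je\bigr).\]
By (iii), the last three terms cancel.
So $\Ric R+\tfrac12\Delta h$ is bounded, and Lemma~\ref{lem:laplace} implies that $\mu$-almost everywhere
\begin{equation}\label{eq:ricci}
\Ric R_0\le0.
\end{equation}

Now linearize the second Bianchi identity.
In local coordinates the result has the form
\[\partial_iR_{jkln}+\partial_jR_{kiln}+\partial_kR_{ijln}-\sum_p\partial_pW^p_{ijkln}=\text{a measure},\]
where $W$ depends linearly on $h$, with smooth coefficients and without derivatives.
In particular, $W$ is bounded.
Apply the theorem of De Philippis and Rindler to the pair $(R,W)$.
At $\mu$-almost every point we get a unit covector $\xi$ such that
\[\xi(a)R_0(b,c,\cdot,\cdot)+\xi(b)R_0(c,a,\cdot,\cdot)+\xi(c)R_0(a,b,\cdot,\cdot)=0.\]

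Let $v$ be the unit vector dual to $\xi$.
Taking $a=v$, we see that $R_0(b,c,\cdot,\cdot)=0$ for $b,c\perp v$.
By the symmetries of $R_0$, it is determined by the quadratic form $S(b)=R_0(v,b,b,v)$ on $v^\perp$.
Moreover, $S(b)=\Ric R_0(b,b)$.
By \eqref{eq:ricci}, we can write $S=-\sum\theta_j^2$ for some covectors $\theta_j$ that vanish on $v$.
It remains to set $\omega_j=\xi\wedge\theta_j$.
\end{proof}

\section{About the converse}\label{sec:converse}

We keep the notation of the previous section and assume in addition that $X$ is a finite locally $\CAT(-1)$ hyperbolic complex.
The next lemma will control the absolutely continuous part of $R$.

\begin{lemma}\label{lem:regular}
For almost every $x\in M$ there are an integer $k\ge0$ and smooth harmonic maps $v_r\colon B(x,r)\to\HH^k$, defined for small $r>0$, whose induced tensors $h_r$ have the following properties.
\begin{enumerate}
\item[(a)] $|h_r|\le C$ and $|\nabla h_r|\le C/r$ on $B(x,r/2)$.
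\item[(b)] For every $N$ there is a constant $C_N$ such that
\[\Bigl|\int\langle h-h_r,\Theta\rangle\Bigr|\le C_N\,r^N\,\|\Theta\|_{C^1}\]
for every smooth symmetric tensor $\Theta$ supported in $B(x,r/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $u$ to the universal covers.
The cover $\tilde X$ is a countable union of closed convex sets that are isometric to balls in hyperbolic spaces; namely, one can take small balls in its open simplices.
So almost every $x$ is a density point of $u^{-1}(F)$ for one of these balls $F\subset\HH^k$.

By (iv), the nonnegative function $f=\dist(u,F)$ is subharmonic.
Its supremum on $B(x,r/2)$ is thus bounded by a constant times its average on $B(x,r)$.
Since the set $\{f\ne0\}$ has density zero at $x$,
\[\sup_{B(x,r/2)}f\le o(1)\cdot\sup_{B(x,r)}f.\]
Iterating, we see that $\eps_r=\sup_{B(x,r)}f$ tends to zero faster than any power of $r$.

Project the restriction of $u$ to $\partial B(x,r)$ onto $F$, and let $v_r\colon B(x,r)\to\HH^k$ be the harmonic extension of the resulting map.
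By convexity, its image lies in $F$ and in a ball of radius $Cr$.
The interior estimates for smooth harmonic maps give
\[|dv_r|\le C,\qquad|\nabla dv_r|\le C/r\quad\text{on}\quad B(x,3r/4),\]
and (a) follows.
The projection $\tilde X\to F$ does not increase distances, so $v_r$ minimizes energy also as a map to $\tilde X$.
By (iv) and the maximum principle,
\begin{equation}\label{eq:close}
|u-v_r|\le\eps_r\quad\text{on}\quad B(x,r).
\end{equation}

To prove (b), we may assume that $N\ge1$; set $s=r^{N+1}$.
Write
\[\Theta(z)=\int\theta(z,a)\cdot a\otimes a\,da,\]
where $\theta$ is supported in $\{z\in B(x,r/2),\ |a|\le1\}$ and $\|\theta\|_{C^1}\le C\|\Theta\|_{C^1}$.
Let $z'=\exp_z(sa)$, and consider the following five functions of $(z,a)$:
\[h(a,a),\quad\frac{E(z,z')}{s^2},\quad\frac{U(z,z')}{s^2},\quad\frac{|v_r(z)-v_r(z')|^2}{s^2},\quad h_r(a,a).\]
The integrals of consecutive functions against $\theta$ differ by at most $C\|\theta\|_{C^1}$ times
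\[s,\qquad s^2,\qquad\eps_r/s,\qquad s/r\]
respectively.
The first bound follows by a change of variables along the geodesic flow, the second from Lemma~\ref{lem:defect}, the third from \eqref{eq:close}, and the last from the interior estimates.
All four quantities are $O(r^N)$.
\end{proof}

\parbf{Sampson's formula.}
Suppose now that $M$ is K\"ahler, and let $(Z_\alpha)$ be a unitary frame of $T^{1,0}M$.
Extend all tensors complex-linearly.
For an algebraic curvature tensor $A$ and a nonnegative symmetric tensor $h$, set
\[\mathcal S(A)=\sum_{\alpha,\beta}A(Z_\alpha,Z_\beta,\bar Z_\beta,\bar Z_\alpha),\qquad
\kappa(h)=(\tr H)^2-\tr(H^2),\]
where $H_{\alpha\beta}=h(Z_\alpha,\bar Z_\beta)$.
The matrix $H$ is Hermitian and nonnegative.
Hence $\kappa(h)\ge0$, with equality exactly when $H$ has rank at most one.

We split the argument of \cite{sampson} into two statements about the operator $R[\,\cdot\,]$.
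The first says that for every bounded $h$,
\begin{equation}\label{eq:total}
\int_M\mathcal S(R[h])=0.
\end{equation}
Indeed, let $\mathcal R$ be the curvature endomorphism of $g$, and let $T$ be the variation of the Levi-Civita connection.
Then
\[R[h](a,b,c,d)=h(\mathcal R(a,b)c,d)+g\bigl((\nabla_aT)(b,c)-(\nabla_bT)(a,c),d\bigr).\]
On a K\"ahler manifold $\mathcal R(Z_\alpha,Z_\beta)=0$, so the first term does not contribute to $\mathcal S$.
Since $\mathcal S$ is the contraction with a parallel tensor, the second term contributes a divergence.

The second says that if $h_v$ is induced by a smooth harmonic map $v$ from an open set in $M$ to $\HH^k$, then
\begin{equation}\label{eq:sampson}
\mathcal S(R[h_v])\le-\kappa(h_v).
\end{equation}
Indeed, $g+\lambda h_v$ is the metric of the graph of $v$ in $M\times\HH^k$, with the metric tensor of the second factor multiplied by $\lambda$.
Set $B=\nabla dv$.
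Differentiating the Gauss equation of the graph at $\lambda=0$ gives
\begin{align*}
R[h_v](a,b,c,d)={}&h_v(a,c)\,h_v(b,d)-h_v(a,d)\,h_v(b,c)\\
&+\langle B(a,d),B(b,c)\rangle-\langle B(a,c),B(b,d)\rangle.
\end{align*}
Since $v$ is harmonic, $\sum B(Z_\alpha,\bar Z_\alpha)=0$.
Therefore
\[\mathcal S(R[h_v])=-\kappa(h_v)-\sum_{\alpha,\beta}|B(Z_\alpha,\bar Z_\beta)|^2.\]

\begin{proof}[Proof of Proposition~\ref{prop:kahler}]
Suppose that $\pi_1M$ acts geometrically on a $\CAT(-1)$ hyperbolic complex.
Since $M$ is aspherical, the group has no torsion, and the action is free.
After subdivision, the quotient $X$ is a finite locally $\CAT(-1)$ hyperbolic complex homotopy equivalent to $M$.
Choose an energy minimizing homotopy equivalence $u\colon M\to X$, and define $h$ and $R$ as above.

By Proposition~\ref{prop:singular}, $\mathcal S(R)$ is a measure.
Its singular part is nonpositive, because
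\[\mathcal S(R_0)=-\sum_{j,\alpha,\beta}|\omega_j(Z_\alpha,Z_\beta)|^2.\]

Let us show that the density of its absolutely continuous part is at most $-\kappa(h)$.
Choose a point $x$ as in Lemma~\ref{lem:regular} that is a Lebesgue point for both $h$ and the measure $\mathcal S(R)$.
In normal coordinates at $x$, set $\eta_r(z)=r^{-m}\eta(z/r)$, where $\eta$ is a smooth probability density supported in the ball of radius $\tfrac14$.

By \ref{lem:regular}(b), the rescaled tensors $z\mapsto h_r(rz)$ converge weakly to the constant $h(x)$ on the ball of radius $\tfrac12$.
By \ref{lem:regular}(a), they are uniformly Lipschitz, so the convergence is uniform.
Further, move the derivatives in $R[\,\cdot\,]$ to $\eta_r$ and apply \ref{lem:regular}(b) with $N=m+4$.
Together with \eqref{eq:sampson}, this gives
\begin{align*}
\int\eta_r\cdot\mathcal S(R)&=\int\eta_r\cdot\mathcal S(R[h_r])+o(1)\\
&\le-\int\eta_r\cdot\kappa(h_r)+o(1)=-\kappa(h(x))+o(1).
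\end{align*}
As $r\to0$, the left-hand side tends to the density at $x$, and the claim follows.

By \eqref{eq:total},
\[0=\int_M\mathcal S(R)\le-\int_M\kappa(h).\]
Thus $H$ has rank at most one almost everywhere.
Since the complex dimension is at least $2$, at almost every point there is a vector $Z\ne0$ such that $h(Z,\bar Z)=0$.
So $h$ is degenerate almost everywhere.

Finally, let $f\colon X\to M$ be a Lipschitz homotopy inverse of $u$; it exists by simplicial approximation.
The Lipschitz map $f\circ u\colon M\to M$ has degree one.
On the other hand, its differential vanishes on the kernel of $h$, so its Jacobian is zero almost everywhere, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Panov \cite{panov} proved that there is a compact quotient $M$ of the complex hyperbolic plane that carries a locally $\CAT(0)$ piecewise Euclidean metric.
Passing to a finite cover, we may assume that the lattice is torsion-free.
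Then $M$ is a closed aspherical K\"ahler surface, and $\pi_1M$ is PE $\CAT(0)$.
This group is word-hyperbolic, since the complex hyperbolic metric has negative curvature.
By Proposition~\ref{prop:kahler}, it is not PH $\CAT(-1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} Brady, N.; Crisp, J.,
\textit{CAT(0) and CAT($-1$) dimensions of torsion free hyperbolic groups.}
Comment. Math. Helv. 82 (2007), 61--85.

\bibitem{BH} Bridson, M.; Haefliger, A.,
\textit{Metric spaces of non-positive curvature.}
Grundlehren der mathematischen Wissenschaften, 319, 1999.

\bibitem{CT} Carlson, J.; Toledo, D.,
\textit{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces.}
Publ. Math. IH\'ES 69 (1989), 173--201.

\bibitem{CD} Charney, R.; Davis, M.,
\textit{The polar dual of a convex polyhedral set in hyperbolic space.}
Michigan Math. J. 42 (1995), 479--510.

\bibitem{CDM} Charney, R.; Davis, M.; Moussong, G.,
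\textit{Nonpositively curved, piecewise Euclidean structures on hyperbolic manifolds.}
Michigan Math. J. 44 (1997), 201--208.

\bibitem{CDR} Cheng, S.-W.; Dey, T.; Ramos, E.,
\textit{Delaunay refinement for piecewise smooth complexes.}
Discrete Comput. Geom. 43 (2010), 121--166.

\bibitem{DMV} Daskalopoulos, G.; Mese, C.; Vdovina, A.,
\textit{Superrigidity of hyperbolic buildings.}
Geom. Funct. Anal. 21 (2011), 905--919.

\bibitem{DOZ} Davis, M.; Okun, B.; Zheng, F.,
\textit{Piecewise Euclidean structures and Eberlein's rigidity theorem in the singular case.}
Geom. Topol. 3 (1999), 303--330.

\bibitem{DPR} De Philippis, G.; Rindler, F.,
\textit{On the structure of $\mathcal A$-free measures and applications.}
Ann. of Math. 184 (2016), 1017--1039.

\bibitem{fuglede} Fuglede, B.,
\textit{The Dirichlet problem for harmonic maps from Riemannian polyhedra to spaces of upper bounded curvature.}
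Trans. Amer. Math. Soc. 357 (2005), 757--792.

\bibitem{GS} Gromov, M.; Schoen, R.,
\textit{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one.}
Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem{kirchheim} Kirchheim, B.,
\textit{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure.}
Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem{KS} Korevaar, N.; Schoen, R.,
\textit{Sobolev spaces and harmonic maps for metric space targets.}
Comm. Anal. Geom. 1 (1993), 561--659.

\bibitem{mccammond} McCammond, J.,
\textit{Constructing non-positively curved spaces and groups.}
Geometric and cohomological methods in group theory, London Math. Soc. Lecture Note Ser. 358, 2009.

\bibitem{openai} OpenAI,
\textit{A hyperbolic group with no geometric CAT(0) action.}
Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{panov} Panov, D.,
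\textit{Complex surfaces with CAT(0) metrics.}
Geom. Funct. Anal. 21 (2011), 1218--1238.

\bibitem{RH} Rivin, I.; Hodgson, C.,
\textit{A characterization of compact convex polyhedra in hyperbolic 3-space.}
Invent. Math. 111 (1993), 77--111.

\bibitem{sampson} Sampson, J. H.,
\textit{Applications of harmonic maps to K\"ahler geometry.}
Contemp. Math. 49 (1986), 125--134.

\end{thebibliography}

\end{document}
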